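\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\def\ve{\varepsilon}
\def\s{\sigma}
\def\R{\mathbb R}
\def\mcF{\mathcal F}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\dist}{dist}

\title{Approaching Convex Sets in Stochastic Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finite two-player stochastic games with vector payoffs, with no assumption on the transitions. Blackwell (1956) proved that in a repeated game every closed convex set is either approachable or excludable. In stochastic games this dichotomy fails. The known characterizations of approachability require a recurrent state, perfect information, or approachability from all initial states at once.

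We settle the general case. For every closed convex set $C$ and every initial state there is a number $v$ with two properties. Player 1 can make the average payoff converge to $C$ with probability at least $v-\ve$. Player 2 can keep it eventually bounded away from $C$ with probability at least $1-v-\ve$. The vector of these numbers is the greatest solution of a system of one-stage inequalities indexed by half-spaces. For rational semi-algebraic data it is algebraic and can be compared with a rational number in polynomial space. In particular, concurrent games with one or several mean-payoff thresholds are decidable. The results extend to every upper semicontinuous quasi-concave utility of the long-run average.

The proof runs, in parallel, several of the probabilistic counters of Hansen, Ibsen-Jensen, and Neyman (2025). When $C$ is a polyhedron, the resulting strategy of Player 1 uses only $(\log n)^{O(1)}$ public memory states in the first $n$ stages.
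\end{abstract}

\section{Introduction}

A long-running system is often judged by several averages at once, such as throughput, delay, and energy use. Its controller wants the vector of averages to end up in a prescribed set, whatever the environment does. If the interaction is a repeated game, Blackwell's theory of approachability says when this is possible. If the actions also move a state, possibly irreversibly, the interaction is a stochastic game, and success may be attainable only with some probability. In this paper we determine that probability for every finite stochastic game and every closed convex set.

\subsection*{Approachability in Repeated Games}

Let $\bar r_n$ be the average of the first $n$ vector payoffs. A set is \emph{approachable} if Player 1 can force $\bar r_n$ to converge to it. It is \emph{excludable} if Player 2 can keep $\bar r_n$ away from it. For a closed convex set $C$ in a repeated game, Blackwell~\cite{Bla56} proved two statements:
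\begin{enumerate}
\item \textbf{Dichotomy}: $C$ is either approachable or excludable.
\item \textbf{Half-space test}: $C$ is approachable if and only if every half-space that contains it is approachable.
\end{enumerate}

\subsection*{The Big Match and the Failure of Blackwell's Theorem}

Both statements are false in stochastic games. In the Big Match~\cite{BF68}, Player 2 chooses $L$ or $R$, and Player 1 either continues or quits. Continuing pays 1 against $L$ and 0 against $R$. Quitting fixes all payoffs from then on at 0 against $L$ and at 1 against $R$. For $0<\rho<1$, the interval $[\rho,1]$ can be approached with probability close to $1-\rho$, and with no higher probability (Section~\ref{sec:main}). So there is no dichotomy.

For the half-space test, let Player 1 choose in the first stage between two absorbing states, with payoffs $(1,-1)$ and $(-1,1)$. Every half-space that contains the nonnegative quadrant contains one of these two vectors. The quadrant itself is approached with probability 0.

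\subsection*{Earlier Work on Stochastic Games with Vector Payoffs}

For scalar payoffs, Mertens and Neyman~\cite{MN81} proved that the \emph{expected} long-run average has a value, which is the same for the limit inferior and the limit superior. Shimkin and Shwartz~\cite{SS93} extended Blackwell's theorem to stochastic games in which a fixed state recurs under all strategies. The closest work to ours is by Milman~\cite{Mil06}, who dropped the recurrence assumption. His conditions use the values of the scalarized games, and they characterize the convex sets that are approachable from all initial states simultaneously. This is the case $v\equiv1$ below. Flesch, Laraki, and Perchet~\cite{FLP18} and Ragel~\cite{Rag} studied absorbing games, mainly for the different goal of placing the expected average payoff near $C$.

Martin's theorem~\cite{Mar98} gives a value to each of the events ``$\bar r_n$ converges to $C$'' and ``$\bar r_n$ has a limit point in $C$''. It does not say that the two values are equal, and it gives no way to find them. To our knowledge, both questions have remained open.

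\subsection*{Computational Complexity of Mean-Payoff Conditions}

When $C$ is a translated orthant, approaching $C$ means meeting several mean-payoff thresholds at once. The corresponding decision problem is coNP-complete for deterministic turn-based games~\cite{VCD15}, and Chatterjee and Doyen~\cite{CD16} solved it for turn-based stochastic games.

With simultaneous moves, the expected scalar average is well studied; see Asadi and Chatterjee~\cite{AC26} for recent bounds. Less is known about the probability of meeting a threshold. Chatterjee and Ibsen-Jensen~\cite{CI15} gave algorithms for almost-sure and positive winning when the threshold is the maximal reward. For other thresholds they proved a hardness result. We know of no earlier procedure for computing the optimal probability, even for a single threshold.

\subsection*{The Role of Probabilistic Counters}

The strategy of Mertens and Neyman keeps one counter, which determines a discount rate. It is analyzed through a potential that depends on the counter and has bounded variation in it. With several constraints, it is natural to keep one counter per constraint and to let the counters determine a weighted sum of the constraints, as in potential-based approachability~\cite{HM01}. But the relative weights may keep moving forever, so the potential need not have bounded variation along the play.

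We overcome this with the main idea of Hansen, Ibsen-Jensen, and Neyman~\cite{HIN25}. To save memory, they confined the counter to a geometric grid and let it jump at random, with the correct expected displacement, in the manner of approximate counting~\cite{Mor78}. They paid for the change of potential at a jump with the small probability of the jump. We use the same accounting for several counters. Jumps are so rare that the potentials attached to neighboring memory states need not be related at all, provided that each is close to one fixed vector.

\subsection*{Contributions of This Paper}

For every finite stochastic game with vector payoffs we prove the following.
\begin{itemize}
\item \textbf{A quantitative dichotomy.} The optimal probabilities of approaching and of excluding a closed convex set add up to 1, from every initial state.
\item \textbf{A half-space test.} The optimal probability of approaching is the greatest vector that passes a one-stage test for each half-space containing the set.
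\item \textbf{Decidability.} For semi-algebraic sets, comparing this probability with a rational number is in PSPACE, and so is deciding almost-sure approachability.
\item \textbf{Small memory.} For polyhedra, Player 1 needs only polylogarithmically many public memory states and no clock.
\end{itemize}
We prove these results more generally for quasi-concave utilities of the average payoff. A linear utility gives back the limiting-average value of~\cite{MN81}.

Our characterization has precedents in spirit. Everett~\cite{Eve57} described the value of a recursive game by one-stage inequalities. Auxiliary games in which one player may stop and collect a given payoff are central in the work of Maitra and Sudderth~\cite{MS96}. Separating hyperplanes were used for turn-based multi-dimensional games by Chatterjee and Velner~\cite{CV17}.

\section{The Stochastic Game Model and Supported Vectors}

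\subsection{Stochastic games with vector payoffs}

A game $\Gamma=(Z,I,J,r,p)$ consists of finite sets $Z$ of states and $I,J$ of actions, a payoff function $r:Z\times I\times J\to\R^d$, and transition probabilities $p(\cdot\mid z,i,j)$ on $Z$. At stage $t$ both players know the past play and the state $z_t$, and they choose $i_t$ and $j_t$ simultaneously. The payoff is $r_t=r(z_t,i_t,j_t)$, and $z_{t+1}$ is drawn from $p(\cdot\mid z_t,i_t,j_t)$. Strategies $\s$ of Player 1 and $\tau$ of Player 2 may be randomized and history-dependent.

We write $\bar r_n=\frac1n\sum_{t\le n}r_t$. The convex hull of the payoff vectors is denoted by $K$, and $\|\cdot\|$ is the maximum norm on $\R^Z$. For $g:Z\times I\times J\to\R$ and $x\in\R^Z$, let $\Val[g,x](z)$ be the value, for the maximizing Player 1, of the matrix game
\[
\Big(g(z,i,j)+\sum_{z'}p(z'\mid z,i,j)\,x(z')\Big)_{i\in I,\,j\in J}.
\]
It is nondecreasing and semi-algebraic in $(g,x)$.

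\subsection{Utilities of the long-run average}

A \emph{utility} is an upper semicontinuous quasi-concave function $f:K\to[0,1]$. Equivalently, every set $C_\ell=\{c\in K:f(c)\ge\ell\}$ is closed and convex. Given a play, let $F_*$ be the infimum, and $F^*$ the maximum, of $f$ over the limit points of $(\bar r_n)$. Then
\[
\{F_*\ge\ell\}=\{\dist(\bar r_n,C_\ell)\to0\},\qquad
\{F^*\ge\ell\}=\{\liminf_n\dist(\bar r_n,C_\ell)=0\}.
\]
Hence $F_*$ and $F^*$ are Borel, and they do not change when finitely many initial stages are deleted. For continuous $f$ they equal $\liminf f(\bar r_n)$ and $\limsup f(\bar r_n)$. For the initial state $z$, put
\[
\underline v(z)=\sup_\s\inf_\tau E_{\s,\tau}F_*,\qquad
\overline v(z)=\inf_\tau\sup_\s E_{\s,\tau}F^*.
\]
Clearly $\underline v\le\overline v$.

\subsection{Memory-based strategies}

We use the terminology of~\cite{HIN25}. A \emph{clock-independent memory-based strategy} draws its action from a distribution determined by the current state and memory state. It draws the next memory state from a distribution determined by the current one and by $(z_t,i_t,j_t,z_{t+1})$. The memory is \emph{public} if the opponent sees it before acting. A guarantee with public memory holds also against an opponent who does not see the memory.

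\subsection{Supported vectors}

Let $u\in[0,1]^Z$. If Player 1 aims at utility $u(z)$ in state $z$, then his target there is $C_{u(z)}$. Two states belong to the same \emph{block} of $u$ if their targets coincide. The common target of a block $B$ is denoted by $C_B$.

\begin{dfn}\label{def:supp}
The vector $u$ is \emph{supported} if the following holds for every block $B$, every affine function $a:\R^d\to\R$ that is strictly positive on $C_B$, and every $\delta>0$. There are $\lambda\in(0,\delta)$ and $x\in\R^Z$ with $\|x-u\|\le\delta$ such that
\begin{equation}\label{eq:supp}
x(z)\le\Val[\lambda\,a\circ r,\,x](z)\qquad\forall z\in B.
\end{equation}
\end{dfn}

Inequality~\eqref{eq:supp} lets Player 1 trade the current payoff, measured by $a$, against his prospects, measured by $x$, at the exchange rate $\lambda$. When $f$ is the indicator of $C\cap K$, the definition amounts to requiring~\eqref{eq:supp} at the states with $u(z)>0$, for every $a$ that is strictly positive on $C\cap K$.

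We use two standard facts from real algebraic geometry~\cite{BCR98}. First, sets defined by first-order formulas over the reals are semi-algebraic. Second:
\begin{itemize}
\item[(SA)] A bounded semi-algebraic function $e:(0,1)\to\R$ has constant sign near $0$ and a limit $e_0$ at $0$. Moreover, there is $b\in(0,1]$ with $|e(\lambda)-e_0|<\lambda^b$ for all sufficiently small $\lambda$.
\end{itemize}

\section{The main result}\label{sec:main}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a stochastic game with vector payoffs, and let $f$ be a utility.
\begin{enumerate}
\item[(a)] Equality of the values: $\underline v=\overline v$. We denote this vector by $v$.
\item[(b)] Characterization: $v$ is supported, and $v\ge u$ for every supported $u$.
\item[(c)] Near-optimal strategies: for every initial state $z_1$ and every $\ve>0$, Player 1 has a clock-independent public-memory strategy $\s$ with $E_{\s,\tau}F_*\ge v(z_1)-\ve$ for every $\tau$.
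\item[(d)] Memory bound: suppose that each set $C_{v(z)}$ is cut out of $K$ by at most $\kappa\ge1$ affine inequalities. Then $\s$ can be chosen so that, against every $\tau$, it almost surely uses $O((\log n)^{3\kappa+1})$ memory states in the first $n$ stages. The implied constant may depend on the play.
\end{enumerate}
\end{thm}

For approachability, the convergence is uniform over the strategies of Player 2, as in Blackwell's theorem.

\begin{cor}[Approachability]\label{cor:app}
Let $C\subseteq\R^d$ be closed and convex, and let $v$ be the value for the indicator of $C\cap K$. Fix $z_1$ and $\ve>0$.
\begin{enumerate}
\item[(a)] Player 1 has a strategy $\s$ such that for every $\delta>0$ there is $n_\delta$ with
\[
P_{\s,\tau}\big(\dist(\bar r_n,C)\le\delta\ \ \forall n\ge n_\delta\big)\ge v(z_1)-\ve-\delta\qquad\forall\tau.
\]
\item[(b)] Player 2 has a strategy $\tau$ with
\[
P_{\s,\tau}\big(\liminf_n\dist(\bar r_n,C)>0\big)\ge1-v(z_1)-\ve\qquad\forall\s.
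\]
\end{enumerate}
\end{cor}

Part (b) cannot be made uniform in the same way. Let Player 1 decide when to move from a state that pays $-1$ to an absorbing state that pays $1$, and let $C=\{0\}$. Then $v=0$, but he can bring the average to $C$ at any prescribed even stage.

\begin{cor}[Computation]\label{cor:comp}
Suppose that $r$ and $p$ are rational. Suppose also that the relation $f(c)\ge\ell$ is given by a quantifier-free formula with rational coefficients and exponents in unary. Then every $v(z)$ is algebraic, and deciding whether $v(z)\ge t$ for a rational $t$ is in PSPACE.
\end{cor}

Call $X\subseteq Z$ \emph{closed} if at each $z\in X$ Player 1 has an action that keeps the next state in $X$ against all actions of Player 2. Let $\Gamma_X$ be the game on $X$ in which he is restricted to such actions.

\begin{cor}[Almost-sure approachability]\label{cor:as}
Player 1 can guarantee $\dist(\bar r_n,C)\to0$ with probability 1 from $z$ if and only if $z$ lies in a closed set $X$ such that, in $\Gamma_X$, the value for the indicator of $C$ is identically 1. For input as in Corollary~\ref{cor:comp}, this is decidable in PSPACE.
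\end{cor}

\textbf{Example.} Consider the Big Match with $C=[\rho,1]$. Let $u$ be $1-\rho$ at the nonabsorbing state and equal to the payoff at the absorbing states. Let $a$ be strictly positive on $C$, take $x=u$, and let Player 1 quit with probability $\lambda\mu$. At the nonabsorbing state, the expected entry in~\eqref{eq:supp} exceeds $1-\rho$ by
\[
\lambda\big(a(1)-\mu(1-\rho)\big)+O(\lambda^2)\ \text{ against }L,\qquad
\lambda\big(a(0)+\mu\rho\big)+O(\lambda^2)\ \text{ against }R.
\]
Since $a(1)>0$ and $(1-\rho)a(0)+\rho a(1)=a(\rho)>0$, some $\mu\ge0$ makes both brackets positive. The conditions at the absorbing states are immediate. So $u$ is supported and $v\ge1-\rho$. If Player 2 plays $L$ independently with probability $\rho'<\rho$, she holds the probability of success to $1-\rho'$. Hence $v=1-\rho$.

This example also shows that unbounded memory is needed in Theorem~\ref{thm:main}(d). By \cite[Theorem~2]{HIN25}, every strategy in the Big Match with finite public memory, even with a clock, can be held to an expected average payoff that is asymptotically at most any given $\delta>0$. By Fatou's lemma it then approaches $[\rho,1]$ with probability at most $\delta/\rho$.

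The proof of Theorem~\ref{thm:main} rests on one lemma about counters, which both players use. Player 1 uses it to guarantee any supported vector. Player 2 uses it, with a single counter, to show that $\overline v$ is supported.

\section{The proof of the main result}

\textbf{The probabilistic counter:}
Let $\Delta(s)=s/\ln^2s$. On $[e^3,\infty)$ this function is increasing, concave, and greater than 2. Let $S$ be the grid that starts at $e^3$ and in which the successor of $s$ is $s^+=s+\Delta(s)$. If $s^-$ is the predecessor of $s$, then $\Delta(s)/2\le s-s^-\le\Delta(s)$. Moreover, $s^\pm/s\to1$ as $s\to\infty$, and $S$ has $O(\log^3n)$ points below $n$.

A \emph{counter} is an $S$-valued process $(s_t)$ driven by \emph{inputs} $y_t\in[-1,1]$. If $y_t\ge0$, it moves from $s=s_t$ to $s^+$ with probability $y_t/(s^+-s)$. If $y_t<0$, it moves to $s^-$ with probability $|y_t|/(s-s^-)$. Otherwise it stays. We never run a counter at the first grid point. Conditionally on the past and on the outcome of stage $t$, the displacement $D_t=s_{t+1}-s_t$ satisfies
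\begin{equation}\label{eq:counter}
ED_t=y_t,\qquad E|D_t|\le1,\qquad ED_t^2\le\Delta(s_t),\qquad P(D_t\ne0)\le2/\Delta(s_t).
\end{equation}

\begin{tcolorbox}[title=The Choice of the Grid]
This is the update rule of~\cite{HIN25}, on a slightly finer grid. On a geometric grid, the rounding error after $n$ stages can be of order $n$. That is harmless for expected payoffs, but our conclusions concern individual plays. With the ratio $1+1/\ln^2s$, the error is $o(n)$ almost surely and jumps are still rare.
\end{tcolorbox}

\begin{lem}\label{lem:noise}
Let $s_1$ be deterministic, and put $N_n=s_{n+1}-s_1-\sum_{t\le n}y_t$. For every $\delta>0$ there is $n_0$, depending only on $\delta$ and $s_1$, such that
\[
P(|N_n|\le\delta n\ \ \forall n\ge n_0)\ge1-\delta.
\]
In particular, $N_n/n\to0$ and $s_n=O(n)$ almost surely.
\end{lem}

\begin{proof}
By~\eqref{eq:counter}, $(N_n)$ is a martingale and $Es_t\le s_1+t$. As $\Delta$ is concave and increasing,
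\[
EN_n^2\le\sum_{t\le n}E\Delta(s_t)\le n\Delta(s_1+n).
\]
Doob's inequality gives
\[
P\Big(\max_{n\le2^{k+1}}|N_n|>\delta2^k\Big)\le\frac{2^{k+1}\Delta(s_1+2^{k+1})}{\delta^24^k}=O(k^{-2}).
\]
Summing over all large $k$ proves the lemma.
\end{proof}

\textbf{Playing with several counters:}
Let $X\subseteq Z$, $u\in[0,1]^Z$, $\eta\in(0,1]$, and $g^1,\dots,g^h:Z\times I\times J\to[-1,1]$. Consider the following hypothesis.
\begin{itemize}
\item[(H)] There are $b,\lambda_0\in(0,1]$ such that, for all $\lambda_1,\dots,\lambda_h>0$ with $\Lambda:=\sum_k\lambda_k\le\lambda_0$, some $x\in\R^Z$ satisfies $\|x-u\|\le\Lambda^b$ and
\begin{equation}\label{eq:H}
x(z)\le\Val\Big[\sum_k\lambda_k(g^k-\eta),\,x\Big](z)\qquad\forall z\in X.
\end{equation}
\end{itemize}

\begin{lem}\label{lem:key}
Assume (H), and let $\ve\in(0,1)$. There are grid points $e^3<M<L$, and a rule that assigns a mixed action of Player 1 to each state in $X$ and each vector of $h$ counter values at least $M$, with the following property.

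Let the play start in $X$, let all counters start at values at least $L$, and let counter $k$ receive the input $g^k(z_t,i_t,j_t)$. Let Player 1 follow the rule until the first stage $\theta\le\infty$ at which the state is outside $X$ or some counter equals $M$. For $t\le\theta$, put $R_t=u(z_t)$ if all counters exceed $M$ at stage $t$, and $R_t=0$ otherwise. Then for every $\tau$, which may depend on the counters:
\begin{enumerate}
\item[(i)] $ER_{\theta'}\ge u(z_1)-\ve$ for every bounded stopping time $\theta'\le\theta$.
\item[(ii)] For every $L'>M$, the expected number of stages $t<\theta$ at which some counter is below $L'$ is at most a constant. This constant does not depend on $\tau$ or on the starting values.
\end{enumerate}
\end{lem}

\begin{proof}
For $s\ge M$ define
\[
\varphi(s)=\frac{\ln M}{\ln s},\qquad w(s)=-\varphi'(s)=\frac{\ln M}{s\ln^2s}.
\]
Then $w$ is decreasing, $\varphi(M)=1$, and $1/(s\ln^2s)\le w(s)\le1/s$. The ratio $w(s')/w(s)$ does not depend on $M$. We can therefore choose the grid point $M$ so large that $h/M\le\lambda_0$, that $(h/M)^b\le\ve/3$, and that for all grid points $s>M$,
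\begin{align}
|w(s')-w(s)|&\le\tfrac\eta4\,w(s)\qquad\forall s'\in[s^-,s^+],\label{eq:M1}\\
6h\,(h/s)^b\ln^4s&\le\tfrac\eta4.\label{eq:M2}
\end{align}
Then choose a grid point $L>M$ with $h\varphi(L)\le\ve/3$.

For a vector $\mathbf s=(s^1,\dots,s^h)$ of grid points at least $M$, let $x^{\mathbf s}$ be a vector given by (H) for the weights $\lambda_k=w(s^k)$. The rule plays an optimal mixed action in the matrix game in~\eqref{eq:H}. Put
\[
\Lambda_t=\sum_kw(s^k_t),\qquad Y_t=x^{\mathbf s_t}(z_t)-\sum_k\varphi(s^k_t).
\]
Let $\mcF_t$ describe the play and the counters up to the beginning of stage $t$. Fix $t<\theta$, write $E_t$ for $E(\cdot\mid\mcF_t)$, and let $y^k_t$ be the input of counter $k$. We split $Y_{t+1}-Y_t$ into three parts.

First, the choice of the mixed action gives
\begin{equation}\label{eq:d1}
E_t\big[x^{\mathbf s_t}(z_{t+1})-x^{\mathbf s_t}(z_t)\big]\ge\eta\Lambda_t-\sum_kw(s^k_t)\,E_ty^k_t.
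\end{equation}

Second, the mean value theorem and~\eqref{eq:M1} give
\[
\varphi(s^k_t)-\varphi(s^k_{t+1})\ge w(s^k_t)\big(s^k_{t+1}-s^k_t-\tfrac\eta4|s^k_{t+1}-s^k_t|\big).
\]
By~\eqref{eq:counter}, it follows that
\begin{equation}\label{eq:d2}
E_t\sum_k\big[\varphi(s^k_t)-\varphi(s^k_{t+1})\big]\ge\sum_kw(s^k_t)\,E_ty^k_t-\tfrac\eta4\Lambda_t.
\end{equation}

Third, let $s=\min_ks^k_t$, so that $1/(s\ln^2s)\le\Lambda_t\le h/s$. By~\eqref{eq:counter}, the probability that some counter jumps is at most $2h/\Delta(s)\le2h\Lambda_t\ln^4s$. By~\eqref{eq:M1}, $\Lambda_{t+1}\le2\Lambda_t$. Comparing both vectors with $u$, we get
\[
\|x^{\mathbf s_{t+1}}-x^{\mathbf s_t}\|\le3\Lambda_t^b\le3(h/s)^b,
\]
and the left side is 0 if no counter jumps. Hence, by~\eqref{eq:M2},
\begin{equation}\label{eq:d3}
E_t\big[x^{\mathbf s_{t+1}}(z_{t+1})-x^{\mathbf s_t}(z_{t+1})\big]\ge-\tfrac\eta4\Lambda_t.
\end{equation}

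Adding~\eqref{eq:d1}, \eqref{eq:d2}, and~\eqref{eq:d3} yields
\begin{equation}\label{eq:drift}
E_t(Y_{t+1}-Y_t)\ge\tfrac\eta2\Lambda_t\qquad\text{on }\{t<\theta\}.
\end{equation}
We have $\|x^{\mathbf s_t}-u\|\le\ve/3$ for all $t\le\theta$. Therefore $Y_1\ge u(z_1)-2\ve/3$. Also $Y_t\le R_t+\ve/3$, where we use $\varphi(M)=1\ge u(z_t)$ if some counter equals $M$. Optional stopping now gives (i).

Since $Y_1\ge-1$ and $Y_t\le2$, inequality~\eqref{eq:drift} also gives $E\sum_{t<\theta}\Lambda_t\le6/\eta$. If some counter is below $L'$, then $\Lambda_t\ge w(L')$. So (ii) holds with the constant $6/(\eta\,w(L'))$.
\end{proof}

\begin{tcolorbox}[title=Rare Jumps Replace Bounded Variation]
Inequality~\eqref{eq:d3} uses no regularity of the map $\mathbf s\mapsto x^{\mathbf s}$. A jump costs $O(\Lambda^b)$ and has probability $\Lambda$ up to logarithmic factors, while the slack per stage is $\eta\Lambda$. We may thus choose $x^{\mathbf s}$ separately for each combination of the constraints.
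\end{tcolorbox}

\textbf{From supported vectors to hypothesis (H):}

\begin{lem}\label{lem:H}
Let $u$ be supported, let $B$ be a block of $u$, and let $\eta\in(0,1/6]$. Let $a_1,\dots,a_h$ be affine functions that are nonnegative on $C_B$ and satisfy $|a_k|\le1/2$ on $K$. Then (H) holds with $X=B$ and $g^k=a_k\circ r+3\eta$.
\end{lem}

\begin{proof}
Choose a finite set $A$ of convex combinations of $a_1,\dots,a_h$ such that every convex combination is within $\eta$, on $K$, of a member of $A$. For $a\in A$, the function $a+\eta$ is strictly positive on $C_B$. Let
\[
e_a(\lambda)=\min\Big(1,\ \inf\big\{\|x-u\|:\ x\le\Val[\lambda(a+\eta)\circ r,\,x]\text{ on }B\big\}\Big).
\]
This function is semi-algebraic. Because $u$ is supported, $\liminf_{\lambda\to0}e_a(\lambda)=0$. By (SA) and the finiteness of $A$, there are $b,\lambda_0\in(0,1]$ with $e_a(\lambda)<\lambda^b$ for all $a\in A$ and $\lambda\le\lambda_0$.

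Given weights with sum $\Lambda\le\lambda_0$, choose $a\in A$ within $\eta$ of $\sum_k(\lambda_k/\Lambda)a_k$ on $K$. Then $\sum_k\lambda_k(g^k-\eta)\ge\Lambda(a+\eta)\circ r$. So any $x$ that witnesses $e_a(\Lambda)<\Lambda^b$ satisfies (H).
\end{proof}

\textbf{The definition of the strategy of Player 1:}
Fix a supported vector $u$ and $\ve\in(0,1)$. For each block $B$, choose a nonempty finite or infinite list $a_{B,1},a_{B,2},\dots$ of affine functions such that $|a_{B,k}|\le1/2$ on $K$ and
\[
C_B=\{c\in K:\ a_{B,k}(c)\ge0\ \ \forall k\}.
\]
Such a list exists by the separation theorem and the Lindel\"of property of $K\setminus C_B$. If $C_B$ is given by at most $\kappa$ inequalities, we use these.

For each $m\ge1$ and each block $B$, apply Lemmas~\ref{lem:H} and~\ref{lem:key} to the first $m$ functions of the list (or all of them, if there are fewer). Use $\eta=1/(6m)$ and the error $\ve2^{-m}$. This gives a rule and grid points $M_{m,B}<L_{m,B}$. Choose grid points $L_1<L_2<\cdots$ with $L_m\ge e^m$ and $L_m\ge\max_BL_{m,B}$.

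The strategy proceeds in \emph{epochs}. Epoch $m$ starts at a stage $T_m$ in some block $B$, with all counters at least $L_m$. The first epoch has $T_1=1$ and one counter, with value $L_1$. During epoch $m$, Player 1 follows the rule for $(m,B)$, and counter $k$ receives the input $a_{B,k}(r_t)+1/(2m)$. The epoch ends at the first stage after $T_m$ at which one of the following holds. The first applicable case is used.
\begin{enumerate}
\item Some counter equals $M_{m,B}$. Player 1 \emph{gives up} and plays a fixed action forever.
\item The state is outside $B$. He discards his counters and starts epoch $m+1$ in the new block, with new counters of value $L_{m+1}$.
\item All counters are at least $L_{m+1}$. He keeps them and starts epoch $m+1$. If the list has an $(m+1)$-th function, he adds a counter for it, with value $L_{m+1}$.
\end{enumerate}
The memory state is the epoch number together with the counters, or else a special state that records giving up. This is a clock-independent memory-based strategy, and we let its memory be public.

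\textbf{Bounding the payoff from below:}

\begin{lem}\label{lem:P1}
This strategy satisfies $E_{\s,\tau}F_*\ge u(z_1)-\ve$ for every $\tau$. If all lists have length at most $\kappa$, it almost surely uses $O((\log n)^{3\kappa+1})$ memory states in the first $n$ stages.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:key}(ii), the expected length of epoch $m$ is bounded by a constant that does not depend on $\tau$. In particular, every epoch ends almost surely. Put $U_m=u(z_{T_m})$ if epoch $m$ is started, and $U_m=0$ if Player 1 has given up before then. By Lemma~\ref{lem:key}(i) and bounded convergence,
\begin{equation}\label{eq:U}
E(U_{m+1}\mid\text{the past up to the start of epoch }m)\ge U_m-\ve2^{-m}.
\end{equation}
So $U_m+\sum_{j<m}\ve2^{-j}$ is a bounded submartingale. Hence $U_m$ converges almost surely to some $U_\infty$, and $EU_\infty\ge u(z_1)-\ve$. It suffices to show that $F_*\ge U_\infty$ almost surely. This is clear if Player 1 gives up, since then $U_\infty=0$.

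Each counter that may ever be created is identified by its epoch $m$ of creation and its index $k$, and its initial value is the constant $L_m$. Give it the input 0 before it is created and after it is discarded. Lemma~\ref{lem:noise} then applies to each of these countably many counters.

Consider a play on which Player 1 never gives up. The sequence $(U_m)$ takes finitely many values, so it is eventually constant. An ending of type 2 changes its value, so there are only finitely many such endings. Thus the play eventually stays in one block $B$, and $C_B=C_{U_\infty}$.

Fix an index $k$ in the list of $B$. From some stage $T$ on, a single counter with some initial value $L$ runs for $a_{B,k}$ and is never discarded. If $m_t$ is the epoch of stage $t$, then for $n\ge T$,
\begin{equation}\label{eq:path}
0<s^k_{n+1}=L+\sum_{t=T}^n\Big(a_{B,k}(r_t)+\frac1{2m_t}\Big)+N_n.
\end{equation}
Since $m_t\to\infty$ and $N_n/n\to0$, we obtain $\liminf_na_{B,k}(\bar r_n)\ge0$. This holds for all $k$. Hence every limit point of $(\bar r_n)$ lies in $C_B$, that is, $F_*\ge U_\infty$.

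Now suppose that all lists have length at most $\kappa$. Almost surely only finitely many counters are created. By Lemma~\ref{lem:noise}, all their values up to stage $n$ are $O(n)$, so they range over $O(\log^3n)$ grid points. Epoch $m$ starts with counter values at least $e^m$, so $O(\log n)$ epochs start by stage $n$. At most $\kappa$ counters run at any time, and the memory bound follows.
\end{proof}

\textbf{The strategy of Player 2:}

\begin{lem}\label{lem:P2}
The vector $\overline v$ is supported.
\end{lem}

\begin{proof}
Write $u=\overline v$. Fix a block $B$ of $u$ and an affine function $a$ that is strictly positive on $C_B$. Rescaling $a$ only rescales $\lambda$, so we may assume that $|a|\le1/2$ on $K$.

Suppose first that $C_B=K$. Then $u(z)\le\inf f$ on $B$, while $u\ge\inf f$ everywhere. As $a>0$ on $K$, the vector $x=u$ satisfies~\eqref{eq:supp} for every $\lambda>0$.

Now suppose that $C_B\ne K$, so that $u>0$ on $B$. Choose $\eta\in(0,1/2]$ with $a>\eta$ on $C_B$, and let $D=\{c\in K:a(c)\le\eta\}$. The set $D$ is compact and disjoint from $C_B$. By upper semicontinuity,
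\[
\ell:=\max\big(\{0\}\cup f(D)\big)<\min_{z\in B}u(z).
\]
Consider the vectors $x$ with $x=u$ off $B$ and $\ell\le x\le u$ on $B$. For $\lambda\in(0,1)$, define a map on these vectors by
\[
x(z)\ \mapsto\ \min\Big(u(z),\ \max\big(\ell,\ \Val[\lambda\,a\circ r,\,x](z)\big)\Big),\qquad z\in B.
\]
The map is monotone, so it has a greatest fixed point $x_\lambda$, which is semi-algebraic in $\lambda$. By (SA), $x_\lambda$ has a limit $x_0$ as $\lambda\to0$. Moreover, there are $b\in(0,1]$ and a set $X\subseteq B$ such that, for all sufficiently small $\lambda$,
\[
\|x_\lambda-x_0\|\le\lambda^b,\qquad x_\lambda<u\text{ on }X,\qquad x_\lambda=u\text{ off }X.
\]

We claim that $x_0=u$. This is clear off $X$, and $x_0\le u$ everywhere. On $X$, the fixed point equation gives $x_\lambda\ge\Val[\lambda\,a\circ r,x_\lambda]$. Therefore (H) holds with the roles of the players exchanged, for $h=1$, the function $g^1=\eta-a\circ r$, the vector $1-x_0$ in place of $u$, and the vectors $x=1-x_\lambda$.

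Fix $z_1\in X$ and $\ve\in(0,1)$. Let Player 2 follow the rule of Lemma~\ref{lem:key} until stage $\theta$, with the counter starting at $L$. If $\theta<\infty$, she switches to a strategy that holds the expectation of $F^*$ to at most $u(z_\theta)+\ve$ from $z_\theta$. Fix any strategy of Player 1.
\begin{itemize}
\item On $\{\theta<\infty\}$ we have $E(1-F^*\mid\mcF_\theta)\ge R_\theta-\ve$. Indeed, if the counter equals $M$, then $R_\theta=0$. Otherwise $z_\theta\notin X$ and $R_\theta=1-u(z_\theta)$, and $F^*$ does not depend on the stages before $\theta$.
\item On $\{\theta=\infty\}$ the counter stays positive. By Lemma~\ref{lem:noise}, $\limsup_na(\bar r_n)\le\eta$ almost surely on this event. So all limit points of $(\bar r_n)$ lie in $D$, and $1-F^*\ge1-\ell$.
\end{itemize}
On $\{\theta>n\}$ we have $R_n=1-x_0(z_n)\le1-\ell$. Applying Lemma~\ref{lem:key}(i) to $\min(\theta,n)$ and letting $n\to\infty$, we get
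\[
1-x_0(z_1)-\ve\ \le\ E\big[R_\theta1_{\{\theta<\infty\}}\big]+(1-\ell)P(\theta=\infty)\ \le\ E(1-F^*)+\ve.
\]
Thus $u(z_1)=\overline v(z_1)\le x_0(z_1)+2\ve$. As $\ve$ is arbitrary, the claim follows.

Since $x_\lambda\to u$, we have $x_\lambda>\ell$ on $B$ for all small $\lambda$. The fixed point equation then gives $x_\lambda\le\Val[\lambda\,a\circ r,x_\lambda]$ on $B$. This is what Definition~\ref{def:supp} requires.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:P1}, every supported $u$ satisfies $u\le\underline v$. By Lemma~\ref{lem:P2}, $\overline v$ is supported, so $\overline v\le\underline v\le\overline v$. This proves (a) and (b). Parts (c) and (d) are Lemma~\ref{lem:P1} with $u=v$.
\end{proof}

\section{Approachability and its computation}

\begin{proof}[Proof of Corollary~\ref{cor:app}]
Part (b) restates $\overline v=v$. For (a), we may assume that $\ve<1$, $v(z_1)>0$, and $K\not\subseteq C$. Then $B=\{z:v(z)>0\}$ is a block with target $C\cap K$. Write $a_k=a_{B,k}$, and use the strategy of Lemma~\ref{lem:P1} with $u=v$.

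Let $G$ be the event that all epochs have endings of type 3. After the first ending of another type, the next term of $(U_m)$ is 0. Stopping the sequence there and using~\eqref{eq:U}, we obtain $P(G)\ge v(z_1)-\ve$.

Fix $\delta>0$. By compactness there is $m$ such that $\dist(c,C)\le\delta$ whenever $c\in K$ and $a_k(c)\ge-1/m$ for all indices $k\le m$ in the list. The expected lengths of the epochs are bounded independently of $\tau$. By Markov's inequality there is therefore $T^*$ with $P(G\cap\{T_m>T^*\})\le\delta/2$ for all $\tau$.

On $G$, counter $k$ is created at stage $T_k$ with value $L_k$ and is never discarded. Let $N^k_n$ be its rounding error. On $G\cap\{T_m\le T^*\}$, inequality~\eqref{eq:path} gives, for $k\le m$ and $n\ge T^*$,
\[
n\,a_k(\bar r_n)\ge-L_m-T^*-\frac n{2m}-|N^k_n|.
\]
Apply Lemma~\ref{lem:noise} to these at most $m$ counters. It gives $n_\delta$, independent of $\tau$, such that outside an event of probability $\delta/2$ the right side is at least $-n/m$ for all $k\le m$ and $n\ge n_\delta$. This proves (a).
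\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:comp}]
By Theorem~\ref{thm:main}(b), $v(z)\ge t$ if and only if some supported $u$ has $u(z)\ge t$. Enumerate the partitions of $Z$. For a given partition, we must decide whether there is $u\in[0,1]^Z$ with $u(z)\ge t$ that satisfies two conditions.
\begin{itemize}
\item The cells of the partition are the blocks of $u$. This is a conjunction of universal and existential statements about points of $K$.
\item For each cell $B$, all coefficient vectors of $a$, and all $\delta>0$: either there is $c\in C_B$ with $a(c)\le0$, or there are $\lambda\in(0,\delta)$, $x$ with $\|x-u\|\le\delta$, and mixed actions that satisfy~\eqref{eq:supp} against every $j\in J$.
\end{itemize}
Points of $K$ are written as convex combinations of the payoff vectors. We obtain a sentence over the reals of polynomial size, with quantifier prefix $\exists\forall\exists$. Sentences with a fixed number of quantifier blocks are decidable in polynomial space~\cite{Ren92}. The same formulas define the half-line $(-\infty,v(z)]$ with rational coefficients, so its endpoint is algebraic.
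\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:as}]
Suppose that $X$ is closed and that the value of $\Gamma_X$ is identically 1. Use the strategy of Lemma~\ref{lem:P1} in $\Gamma_X$, with $u\equiv1$ and $\ve=1/2$, and restart it whenever it gives up. Given the past, each attempt never gives up with probability at least $1/2$. So almost surely there is a last attempt, and along it the average approaches $C$.

Conversely, let $X$ be the set of states from which Player 1 can approach $C$ with probability 1, and let $\s$ do so from $z\in X$. Consider a history that has positive probability under $\s$ and some $\tau$. The continuation of $\s$ after this history must also approach $C$ with probability 1, so the history ends in $X$. Hence, after such histories, $\s$ uses only actions that keep the state in $X$. It follows that $X$ is closed and that $\s$ guarantees 1 in $\Gamma_X$.

For the complexity bound, enumerate the sets $X$ and apply Corollary~\ref{cor:comp}.
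\end{proof}

\section{Future Directions and Open Problems}

Our results concern convex targets and the realized average payoff. They do not address the goal, studied in~\cite{FLP18,Rag}, of placing the expected average in a target set. Within our setting, three questions remain open.
\begin{itemize}
\item Complexity: for orthants, the problem of Corollary~\ref{cor:comp} is coNP-hard~\cite{VCD15} and lies in PSPACE. What is its exact complexity?
\item Memory of Player 1: can the exponent in Theorem~\ref{thm:main}(d) be made independent of the number of constraints? Does polylogarithmic memory suffice for every closed convex set?
\item Memory of Player 2: the proof of Lemma~\ref{lem:P2} uses unspecified continuation strategies. How much memory does Player 2 need to exclude a convex set with near-optimal probability?
\end{itemize}

\end{document}
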